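# Random-walk cuckoo insertion: all bucket sizes up to the threshold, and $O(1/\varepsilon)$ time at load $1-\varepsilon$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We analyse the standard random-walk insertion algorithm for cuckoo hashing with $d$ choices, buckets of size $b$, and $r$ copies of each key. For all fixed parameters with $b(d-r)\ge2$ and every load below the orientability threshold, the insertion time has an exponential tail. Insertions therefore take constant expected time, and with high probability each takes $O(\log n)$ time and the total time is linear, even with deletions. For $r=1$ we also show that filling a table to load $1-\varepsilon$ takes $O(1/\varepsilon)$ expected time per insertion. This holds as soon as $d$ or $b$ exceeds, by any constant factor, the $\Theta(\log(1/\varepsilon))$ minimum needed for a placement to exist.

## 1. Introduction

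A table has $n$ buckets, each of capacity $b$. A key $x$ has $d$ *positions* $(x,1),\dots,(x,d)$, whose *hash values* are independent uniformly random buckets. The key must be stored at $r<d$ of its positions. Cuckoo hashing is the case $r=1$. In general a placement is an $(r,b)$-orientation of a random $d$-uniform hypergraph. Put
$$D=b(d-r).$$
We write "whp" for "with probability $1-o(1)$ as $n\to\infty$".

Loh and Pagh [LP] treated the case $D=1$, in which evictions involve no choice. They found the threshold and showed that below it, insertion by eviction builds the table in linear time whp.

For $D\ge2$, Lelarge [L, Theorem 1] gave an explicit $c^*=c^*(d,r,b)$ with the following property. The uniformly random $d$-uniform hypergraph with $n$ vertices and $\lfloor cn\rfloor$ edges is whp $(r,b)$-orientable if $c<c^*$, and whp is not if $c>c^*$. This is the only result on orientations that our proofs use. We study the algorithmic question for all $D\ge 2$.

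**Random-walk insertion.** Each key in the table has $r$ *used* positions. To insert $x$, mark $(x,1),\dots,(x,r)$ as used. For each of them in turn, make it *active* and perform the following *walk*.

1. Probe the bucket $v$ to which the active position hashes. If $v$ has room, store the copy there and stop.
2. Otherwise choose uniformly one of the $b$ copies in $v$, say the one at position $(y,j)$. Choose uniformly one of the $d-r$ unused positions $(y,j')$.
3. Replace the chosen copy by the incoming one. Mark $(y,j)$ unused, mark $(y,j')$ used and active, and return to step 1.

For $r=1$ this is the usual algorithm of [FPSS, DW]. Let $T$ denote the number of evictions in an insertion.

### Previous work

Analysing this algorithm is the first problem in Mitzenmacher's survey [M]. The results below all concern $r=1$.

* **Buckets of size one.** Polylogarithmic bounds were proved in [FMM, FPS], and constant bounds in restricted ranges in [FJ, W]. Bell and Frieze [BF] proved constant expected time for all fixed $d\ge3$ and $c<c^*$. Their tail bound is superpolynomial but not exponential, and they do not quantify the dependence on the load. They allow deletions if at most $cn$ keys are ever inserted.
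* **Larger buckets.** Dietzfelbinger and Weidling [DW] left the random walk open. Frieze and Petti [FP] proved a constant bound for $d=2$ at load $1-\varepsilon$ when $b=\Omega(\varepsilon^{-2}\log(1/\varepsilon))$. This is exponentially larger than the bucket size needed for a placement to exist.
* **High load.** Insertion time $O(1/\varepsilon)$ with $O(\log(1/\varepsilon))$ slots per key has been a goal since [FPSS, DW]. Kuszmaul and Mitzenmacher [KM] achieved it with a different algorithm. They ask whether the random walk takes even $\mathrm{poly}(1/\varepsilon)$ time when $d=\Theta(\log(1/\varepsilon))$, and what can be proved about it with buckets. Bell and Kuszmaul [BK] gave a different insertion rule for buckets. Krapivin and Kuszmaul [KK] obtained time $O(\log(1/\varepsilon))$ in a different table with correlated hash values.

### Results

A *workload* is a sequence of insertions and deletions, fixed independently of the hash values, that involves at most $2bn$ keys and in which no key enters the table twice. It may start from any placement chosen without looking at the hash values of the keys still to be inserted. Longer sequences can therefore be cut into workloads of $bn$ operations.

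**Theorem 1.** Fix $d,b,r$ with $D\ge2$, and fix $c<c^*$. There is a constant $C$ such that the following holds for every workload with at most $cn$ keys present at any time. There is an event $\mathcal G$ of probability $1-o(1)$ such that every insertion satisfies
$$\Pr(T>t\mid\mathcal G)\le Ce^{-t/C}\qquad\text{for all }t\ge0 .$$
Moreover, whp every insertion makes at most $C\ln n$ evictions, and the whole workload makes at most $Cn$.

The hash values form a simple hypergraph with probability bounded away from zero, so Theorem 1 also holds in the model of [LP, L]. Together with [LP], it shows that insertion by eviction orients random hypergraphs in linear time below the threshold, for all parameters.

In the next two theorems $r=1$, and $d,b$ may vary with $n$ subject to $db\le(\ln n)^2$. The *load* is the number of keys divided by $bn$. Define
$$\varepsilon_0=\tfrac1b\,\mathbb E\,(b-\mathrm{Poisson}(db))^+,\qquad I=b(d-1-\ln d).$$
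Elementary estimates and the Chernoff bound give
$$e^{-db}\le\varepsilon_0\le e^{-I},\qquad 0.3D\le I\le D,\qquad db\le2D. \tag{1}$$
A bucket cannot store more keys than hash to it. So no algorithm can reach load $1-\varepsilon$ if $\varepsilon$ is appreciably smaller than $\varepsilon_0$.

**Theorem 2.** For each $\theta\in(0,1]$ there is $C=C(\theta)$ with the following property. Suppose that $n^{-1/4}\le\varepsilon\le1/C$ and $\ell:=\ln(\varepsilon/\varepsilon_0)\ge1/D$. Insert at most $(1-\varepsilon)bn$ keys into an empty table. There is an event $\mathcal G$ of probability $1-o(1)$ such that each insertion, made at load $1-\varepsilon'$ say, satisfies
$$\mathbb E(T\mid\mathcal G)\le \frac{C}{\varepsilon'}\Big(\frac{db}{\ell}\Big)^{1+\theta}.$$

For any fixed $\alpha>0$ and all small $\varepsilon$, this gives the following bounds.

| Scheme | Condition | Expected evictions |
|---|---|---|
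| $b=1$ | $d\ge(1+\alpha)\ln(1/\varepsilon)$ | $O_\alpha(1/\varepsilon)$ |
| $d=2$ | $b\ge(1+\alpha)\ln(1/\varepsilon)/(1-\ln2)$ | $O_\alpha(1/\varepsilon)$ |
| any | $\varepsilon\ge(1+2/D)\,\varepsilon_0$ | $\varepsilon^{-1}\,\mathrm{polylog}(1/\varepsilon)$ |

In the first two rows, replacing $1+\alpha$ by $1-\alpha$ would admit parameters for which no placement exists. The time in the first row is tight for this algorithm, since each newly examined hash value finds a free slot with probability $\varepsilon$.

**Theorem 3.** For $\alpha,\theta\in(0,1]$ there is $C=C(\alpha,\theta)$ with the following property. Suppose that $n^{-1/4000}\le\varepsilon\le1/C$ and $I\ge(1+\alpha)\ln(1/\varepsilon)$. For every workload whose load never exceeds $1-\varepsilon$, there is an event $\mathcal G$ of probability $1-o(1)$ such that every insertion satisfies
$$\Pr(T>t\mid\mathcal G)\le C\exp(-\varepsilon^{1+\theta}t/C)\qquad\text{for all }t\ge0.$$

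Thus the expected time is at most $\varepsilon^{-1-o(1)}$ even with deletions and an adversarial starting placement. We do not determine how the constant in Theorem 1 grows as $c\to c^*$.

### Method

Suppose that walks survive for $t$ steps with probability at least $e^{-\gamma t}$. The occupation measure of a random surviving path is then nearly stationary, as in Donsker–Varadhan theory. The main step, Lemma 5, shows that this measure cannot concentrate on a small set. Expansion then forces it onto moves that end the walk, which is a contradiction.

Sparsity of small sets and slack in Hall's condition were also used in [FPS, BF]. Counting first-time probes is an idea from [KM]. The use of balls with at most one cycle is standard; see [LS].

**Conventions.** We work in two regimes. In the *fixed* regime, $d,b,r$ are constants. In the *variable* regime, $r=1$ and $db\le(\ln n)^2$. A *basic constant* may depend on $d,b,r$ in the fixed regime and is absolute in the variable regime. In both, $db/D$ is bounded by a basic constant. Throughout, $D\ge2$ and $n$ is large.

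## 2. The random graph

Pad the workload to $N=2bn$ keys. Let $G$ be the bipartite multigraph of keys and buckets, with one edge for each position. Two parallel edges count as a cycle. For a set $S$ of buckets, let $z_x(S)$ be the number of positions of $x$ that hash into $S$. Put
$$\Lambda=2db,\qquad k=\Big\lfloor\frac{\ln n}{100\ln\Lambda}\Big\rfloor .$$
Call a path $v_0x_1v_1\dots x_tv_t$ of $G$, with buckets $v_i$ and keys $x_i$, *heavy* if $\sum_i\deg v_i>10\Lambda(t+1)$.

**Lemma 4.** For every $\eta>0$ there is $\sigma(\eta)>0$, depending only on $\eta$ and basic constants, such that whp:

* **(G1)** Every ball of radius $2k$ has at most $n^{0.6}$ vertices and at most one cycle. At most $n^{0.6}$ buckets have a cycle in their ball.
* **(G2)** For every set $S$ of at most $\sigma(\eta)n$ buckets and every set $A$ of at most $b|S|$ keys,
$$\sum_{x\in A}(z_x(S)-1)\le(1+\eta D)|S|.$$
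* **(G3)** For every $t\ge1$, at most $n$ paths with $t$ keys are heavy.

*Proof.* (G1). A given connected bipartite graph with $p$ keys, $q$ buckets and $j\ge1$ edges has at most
$$N^pn^q(d/n)^j\le\Lambda^jn^{p+q-j}$$
copies in expectation.

A ball with two cycles contains a connected leafless subgraph with $j=p+q+1\le8k+2$. There are $O(k^3)$ types of these, so their expected number is $O(k^3\Lambda^{8k+2}/n)=o(1)$.

A bucket with a cycle in its ball is the end of a possibly trivial path attached to a cycle, with at most $4k+1$ edges in all. The expected number of these is $O(k^2\Lambda^{4k+1})\le n^{0.05}$.

Finally, the expected number of paths with at most $4k$ edges is at most $n^{1.05}$, and any two vertices of a ball are joined by such a path. Markov's inequality gives (G1).

(G2). Let $s=|S|$, $y=s/n$ and $j=\lfloor(1+\eta D)s\rfloor+1$. A violation requires $p\le bs$ keys with $p+j$ positions hashing into $S$. For a given $s$, this has probability at most
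$$\Big(\frac ey\Big)^s\sum_{p=1}^{bs}\Big(\frac{eN}{p}\Big)^p2^{dp}y^{p+j}
\le\Big(\frac ey\Big)^s bs\,e^{2bs}\,2^{dbs}y^j
\le\big(e^{3db/D}y^{\eta}\big)^{Ds}.$$
Choose $\sigma(\eta)$ so that the last base is at most $1/2$ for $y\le\sigma(\eta)$. The bound is then at most $2^{-s}$ and tends to $0$ for each fixed $s$. Its sum over $s$ is therefore $o(1)$.

(G3). The expected number of paths with $t$ keys is at most $n\Lambda^{2t}$. Given a path, the number of other edges at its buckets is binomial with mean at most $\Lambda(t+1)$. If the path is heavy, this number exceeds $9\Lambda(t+1)$, which has probability at most $e^{-7\Lambda t}$. So the number $H_t$ of heavy paths has mean at most $ne^{-t}$. Markov's inequality handles all $t>\ln\ln n$ simultaneously.

Let $t\le\ln\ln n$. All degrees are at most $(\ln n)^3$, except with probability $e^{-\Omega((\ln n)^3)}$. When this holds before and after resampling one hash value, the resampling changes $H_t$ by at most $4(t+1)(\ln n)^{6t}=n^{o(1)}$. In all cases $H_t\le(dN)^{2t}$. The Efron–Stein inequality gives $\operatorname{Var}H_t\le n^{1+o(1)}$, so $\Pr(H_t>n)\le n^{-1+o(1)}$. A union bound completes the proof. ∎

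## 3. Surviving paths cannot concentrate

A *configuration* consists of one of the at most $4bn+1$ sets of present keys that occur in the workload, a choice of $r$ used positions for each key, and the stored copies. Every used position holds a copy, except at most $r$ that are active or waiting for their walk. Each bucket holds at most $b$ copies.

An *option* at a full bucket $v$ is a copy stored in $v$ together with an unused position of the same key. Each full bucket has exactly $D$ options. An option $a$ at $v$ has tail $a^-=v$, and its head $a^+$ is the hash value of its unused position.

We allow a set $Z$ of unused positions to be *hidden*. This set is empty except in the proof of Theorem 2. An option is an *arc* if its position is not hidden and its head is full. The arcs form the *eviction digraph* $\Gamma$ on the full buckets. Write $\operatorname{arcs}(S)$ for the number of arcs with both ends in $S$.

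Let $P_t$ count the directed paths of $t$ arcs in $\Gamma$ that have distinct buckets and distinct keys. For $0<\gamma\le1/2$, say that $\Gamma$ *decays at rate $\gamma$* if
$$P_t\le3nD^te^{-\gamma t}\qquad\text{for all }t\ge0 .$$

For the rest of this section, assume (G2) and (G3), and suppose that $\Gamma$ does **not** decay at rate $\gamma$.

### The occupation measure

Fix $t$ violating the bound. Since $P_t\le nD^t$, we have $t>1/\gamma$. After discarding the heavy paths, at least $nD^te^{-\gamma t}$ paths remain. Choose one uniformly, and call its buckets $X_0,\dots,X_t$ and its arcs $A_1,\dots,A_t$. For buckets $v$ and options $a$, define
$$\mu(v)=\frac1t\sum_{i=0}^t\Pr(X_i=v),\qquad
\nu(a)=\frac1t\sum_{i=1}^t\Pr(A_i=a),\qquad
\pi(a)=\frac{\mu(a^-)}D .$$
The measure $\nu$ has mass $1$ and is supported on arcs. Both $\mu$ and $\pi$ have mass $1+1/t\le1+\gamma$. The $\nu$-mass entering $v$ and the $\nu$-mass leaving $v$ are each at most $\mu(v)$.

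Writing $H$ for entropy, the chain rule gives
$$\ln n+t\ln D-\gamma t\le H(X_0)+\sum_{i=1}^tH(A_i\mid X_{i-1}).$$
Each conditional entropy is at most $\ln D$, so $H(X_0)\ge\ln n-\gamma t$.

Now apply Gibbs' inequality with the sub-probability vectors $\nu(\cdot)/\mu(v)$ on the options at $v$. It bounds the sum of the conditional entropies by $t\ln D-t\sum_a\nu(a)\ln(\nu(a)/\pi(a))$. Since $H(X_0)\le\ln n$, we obtain
$$\sum_a\Big[\nu(a)\ln\frac{\nu(a)}{\pi(a)}-\nu(a)+\pi(a)\Big]\le2\gamma. \tag{2}$$
Each summand is at least $(\sqrt{\nu(a)}-\sqrt{\pi(a)})^2$. Hence every set $B$ of options satisfies $|\sqrt{\nu(B)}-\sqrt{\pi(B)}|\le\sqrt{2\gamma}$, and so
$$\pi(B)\le2\nu(B)+4\gamma,\qquad|\pi(B)-\nu(B)|\le4\sqrt\gamma. \tag{3}$$

Since $\mu(v)\ge\Pr(X_t=v)/t$, we have $\mathbb E\ln\mu(X_t)\ge-\ln n-\ln t$. Gibbs' inequality gives $\mathbb E\ln\mu(X_0)\le\ln2-H(X_0)$. Telescoping along the path,
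$$\sum_a\nu(a)\ln\frac{\mu(a^+)}{\mu(a^-)}
=\frac{\mathbb E\ln\mu(X_t)-\mathbb E\ln\mu(X_0)}t
\ge-\gamma-\frac{\ln 2t}t. \tag{4}$$

Finally, each position belongs to at most $r$ options, and our paths are not heavy. So for a basic constant $K$,
$$\sum_{\text{arcs }a}\mu(a^+)\le r\sum_v\mu(v)\deg v\le20r\Lambda\le KD. \tag{5}$$

For $\lambda>0$, put $S_\lambda=\{v:\mu(v)\ge\lambda/n\}$. This set consists of full buckets.

**Lemma 5.** There are basic constants $\eta,\sigma,\gamma_0>0$ such that $|S_\eta|>\sigma n$ whenever $\gamma\le\gamma_0$.

The idea is that a nearly stationary flow inside a sparse set can split but can hardly ever merge. So $\mu$ must drop along almost every step, which contradicts (4).

*Proof.* We choose a small $\eta$ at the end. Let $\sigma=\sigma(\eta)$. Take $\gamma_0$ so small that $4\sqrt\gamma\le\eta$ and $(\ln2t)/t\le\eta$.

Let $S=S_\eta$ and suppose that $|S|\le\sigma n$. The complement of $S$ has $\mu$-mass at most $\eta$. So the arcs not inside $S$ have $\nu$-mass at most $2\eta$.

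For each key with a copy in $S$, choose one such copy whose bucket has the largest $\mu$, and call it *leading*. Call an arc inside $S$ *primary* if it evicts a leading copy, and *secondary* otherwise. When $r=1$, there are no secondary arcs.

For $u>0$, apply (G2) to $S'=\{v\in S:\mu(v)\ge u\}$ and the keys with a copy in $S'$. Each such key $x$ has its leading copy in $S'$. So $z_x(S')-1$ is at least the number of its other copies in $S'$ plus the number of its primary arcs inside $S'$. Integrating over $u$ gives
$$\sum_{a\text{ primary}}\min\{\mu(a^-),\mu(a^+)\}
+\sum_{\substack{\text{non-leading}\\\text{copies in }S}}\mu(\text{bucket of the copy})
\le(1+\eta D)(1+\eta).$$
The second sum is at least the $\nu$-mass of the secondary arcs. The primary and secondary arcs together have $\nu$-mass at least $1-2\eta$. Therefore
$$\sum_{a\text{ primary}}\big[\min\{\mu(a^-),\mu(a^+)\}-\nu(a)\big]\le4\eta D, \tag{6}$$
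and every summand is nonnegative.

Let $B_1$ be the set of primary arcs with $\mu(a^+)>\frac34\mu(a^-)$. By (6) and (3),
$$\tfrac34D\,\pi(B_1)\le\nu(B_1)+4\eta D\le\pi(B_1)+\eta+4\eta D.$$
Since $D\ge2$, we have $\frac34D-1\ge D/4$. Thus $\pi(B_1)\le18\eta$.

Each secondary arc has a unique primary *partner* with the same unused position. The partner has at least as much $\pi$-mass. So $B_1$ and the secondary arcs with partners in $B_1$ have total $\pi$-mass at most $18r\eta$, and hence $\nu$-mass at most $(18r+1)\eta$.

For a primary arc $a\notin B_1$, the summand in (6) equals $\mu(a^+)-\nu(a)$. This is at least the $\nu$-mass of the secondary arcs with partner $a$. So the remaining secondary arcs have $\nu$-mass at most $4\eta D$. They exist only in the fixed regime, where $D$ is a basic constant.

We have shown that $\mu(a^+)\le\frac34\mu(a^-)$ for all arcs outside a set $B$ with $\beta:=\nu(B)\le K_1\eta$. Here $K_1$ is a basic constant independent of $\eta$. By (2), Jensen's inequality and (5),
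$$\sum_{a\in B}\nu(a)\ln\frac{\mu(a^+)}{\mu(a^-)}
=\sum_{a\in B}\nu(a)\ln\frac{\nu(a)}{\pi(a)}+\sum_{a\in B}\nu(a)\ln\frac{\mu(a^+)}{D\nu(a)}
\le2\gamma+\beta+\beta\ln\frac K\beta .$$
Combining this with (4) gives
$$-2\eta\le-(1-\beta)\ln\tfrac43+2\eta+\beta+\beta\ln(K/\beta).$$
As $\eta\to0$, the left side tends to $0$ and the right side to $-\ln\frac43$. A sufficiently small basic constant $\eta$ gives a contradiction. ∎

From now on, $\eta,\sigma,\gamma_0$ are the constants of Lemma 5.

**Lemma 6.** Let $0<\zeta<1$ and $\lambda_*=\min\{\gamma_0,\ \eta(\zeta/8)^{\lceil8/\zeta\rceil}\}$. Suppose that
$$D|S|-\operatorname{arcs}(S)\ge\zeta Dn$$
for every set $S$ of full buckets with $\sigma n\le|S|\le n'$. If $\gamma\le\lambda_*$, then $|S_{\lambda_*}|>n'$.

*Proof.* Suppose that $\sigma n\le|S_\lambda|\le n'$ and $\gamma\le\zeta\lambda/8$. The options at $S_\lambda$ that are not arcs inside $S_\lambda$ have $\pi$-mass at least $\zeta\lambda$. By (3), they have $\nu$-mass at least $\zeta\lambda/4$. Hence the complement of $S_\lambda$ has $\mu$-mass at least $\zeta\lambda/4$.

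Buckets outside $S_{\zeta\lambda/8}$ carry at most $\zeta\lambda/8$ of this mass. Each bucket outside $S_\lambda$ carries less than $\lambda/n$. Therefore
$$|S_{\zeta\lambda/8}|\ge|S_\lambda|+\zeta n/8 .$$
Start from $\lambda=\eta$, using Lemma 5. This increase cannot happen $\lceil8/\zeta\rceil$ times, so the size exceeds $n'$ before then. ∎

## 4. Decay in every configuration

**Proposition 7.** In the setting of Theorem 1 there is a constant $\gamma>0$ such that whp the digraph of every configuration decays at rate $\gamma$.

*Proof.* For a set $X$ of keys, define
$$w_X(S)=\sum_{x\in X}\big(z_x(S)-(d-r)\big)^+,\qquad
Y(X)=\max_{|S|\ge\sigma n}\big(w_X(S)-b|S|\big).$$
Every placement of $X$ stores at least $w_X(S)$ copies in $S$. So $Y(X)\le0$ if a placement exists. Changing one key changes $Y$ by at most $r$.

Fix $c'\in(c,c^*)$, and let $X'$ consist of $\lfloor c'n\rfloor$ random keys. Resample each key that has a repeated hash value or duplicates an earlier edge. This changes $O(1)$ keys in expectation and produces the uniform hypergraph. Since $|Y|=O(n)$, Lelarge's theorem gives $\mathbb EY(X')\le o(n)$.

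Now let $|X|\le cn$, and extend $X$ to such a set $X'$ by adding independent keys. Each added key hashes entirely into the maximising set for $X$ with probability at least $\sigma^d$. Therefore
$$\mathbb EY(X)\le-\sigma^d(c'-c)n+o(n).$$
By McDiarmid's inequality, $Y(X)\le-\frac12\sigma^d(c'-c)n$ except with probability $e^{-\Omega(n)}$. So whp this holds for all key sets of the workload.

Take a configuration with key set $X$, and a set $S$ of at least $\sigma n$ full buckets. If all unused positions of $x$ hash into $S$, then $x$ has at most $z_x(S)-(d-r)$ copies in $S$. Every copy in $S$ of any other key has an option leading out of $S$. Hence
$$D|S|-\operatorname{arcs}(S)\ge b|S|-w_X(S)\ge\tfrac12\sigma^d(c'-c)n .$$
So the hypothesis of Lemma 6 holds with a constant $\zeta$ and $n'=n$. Failure of decay at rate $\lambda_*$ would give $|S_{\lambda_*}|>n$, which is impossible. ∎

**Proposition 8.** Consider the variable regime, with at most $bn$ keys present at any time. For $\alpha,\theta\in(0,1]$ there are $D_0,c_1>0$, depending only on $\alpha$ and $\theta$, with the following property. Suppose that
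$$D\ge D_0,\qquad n^{-1/2}\le\delta\le\tfrac12,\qquad I\ge(1+\alpha)\ln(1/\delta).$$
Then whp every eviction digraph with at most $(1-\delta)Dn$ arcs decays at rate $c_1\delta^{1+\theta}$.

*Proof.* Choose, in this order,
$$p=\frac\alpha{120},\quad \tau=\frac{p}{\ln(1/p)},\quad\omega=\Big(\frac\tau8\Big)^{1/\theta},\quad\eta'=\frac{\tau\omega}8,\quad y=\min\{p,\sigma(\eta')\},\quad\zeta=\frac{\sigma y}4 .$$
Take $\lambda_*$ from Lemma 6, let $c_1=\lambda_*\tau^2/300$, and let $D_0$ be large in terms of these constants. We assume (G2) for $\eta'$ as well as for $\eta$.

*Step 1: large sets expand.* For integers $0\le z\le d$,
$$z-1\le\frac{d-1}2+\frac{z(z-1)}{2d},$$
because the difference of the two sides is $(d-z)(d-z+1)/(2d)$. Summing over the keys stored in $S$ gives
$$\operatorname{arcs}(S)\le\frac{D|S|}2+\sum_{x\text{ present}}\frac{z_x(S)(z_x(S)-1)}{2d}.$$
If $|S|=sn$, the last sum has mean at most $Dns^2/2$. It depends on at most $2Dn$ hash values, and each changes it by at most $1$. By McDiarmid's inequality, it exceeds its mean by $2n\sqrt D$ with probability at most $e^{-4n}$.

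A union bound over $S$ and the key sets shows that whp, in every configuration,
$$D|S|-\operatorname{arcs}(S)\ge Dn\Big(\frac{s(1-s)}2-\frac2{\sqrt D}\Big).$$
For $\sigma\le s\le1-y$ this is at least $\zeta Dn$.

*Step 2: sets of size at least $\delta n/2$ receive many positions.* Consider a key set of the workload with $m\ge(1-y)bn$ keys. We claim that whp every set $W$ of $w\ge\delta n/2$ buckets receives at least $(b+\tau D)w$ of their positions.

Let $Q$ be the number received and put $q=1/d+p<1$. Markov's inequality applied to $q^Q$ gives
$$\begin{aligned}
\frac1w\ln\Pr\big(Q<(b+\tau D)w\big)
&\le(b+\tau D)\ln\frac1q-(1-q)\frac{dm}n\\
&\le-I+\Big(y+2p+\tau\ln\frac1p\Big)D\\
&\le-I+\frac{\alpha I}9,
\end{aligned}$$
where we used (1). The number of choices for $W$ is at most $(2e/\delta)^w\le\exp(w(2+I-\alpha I/2))$. For large $D_0$, the failure probability at size $w$ is therefore at most $e^{-w}$. Summing over $w$ and over the key sets proves the claim.

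*Step 3: the measure reaches almost every bucket.* Let $\gamma=c_1\delta^{1+\theta}$. Suppose that a digraph with at most $(1-\delta)Dn$ arcs fails to decay at rate $\gamma$. Let $U_\lambda$ be the set of all buckets outside $S_\lambda$. Step 1 and Lemma 6 give $|U_{\lambda_*}|<yn$. In particular, at least $(1-y)bn$ keys are present, so Step 2 applies.

We claim that if $\lambda\le\lambda_*$ and $\gamma<\tau\lambda\delta/32$, then
$$|U_{\tau\lambda/8}|<\max\{\delta n/2,\ \omega|U_\lambda|\}. \tag{7}$$
Suppose not, and write $W=U_{\tau\lambda/8}\subseteq U=U_\lambda$. At least $(b+\tau D)|W|$ positions of present keys hash into $W$. Among them:

* at most $b|W|$ hold stored copies;
* at most $d\le\tau D|W|/4$ belong to the key that is not stored;
* by (G2), at most $(1+\eta'D)|U|\le2\eta'D|U|\le\tau D|W|/4$ are unused positions of keys stored in $U$.

The rest give a set $B$ of at least $\tau D|W|/2$ options with tail in $S_\lambda$ and head in $W$. Thus
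$$\pi(B)\ge\frac{\tau\lambda|W|}{2n},\qquad \nu(B)\le\mu(W)\le\frac{\tau\lambda|W|}{8n}.$$
By (3), $4\gamma\ge\tau\lambda|W|/(4n)\ge\tau\lambda\delta/8$. This contradicts the assumption on $\gamma$ and proves (7).

Let $J=\lceil\ln\delta/\ln\omega\rceil$ and $\bar\lambda=\lambda_*(\tau/8)^J$. Then $\bar\lambda\ge\lambda_*\tau\delta^\theta/8$, so $\gamma<\tau\bar\lambda\delta/32$. We may therefore apply (7) $J$ times, which gives $|U_{\bar\lambda}|\le\delta n/2$.

The buckets of $S_{\bar\lambda}$ now have at least $(1-\delta/2)Dn$ options. At least $\delta Dn/2$ of them are not arcs. These have $\pi$-mass at least $\delta\bar\lambda/2$ and $\nu$-mass zero. By (3), $\gamma\ge\delta\bar\lambda/8$, a contradiction. ∎

## 5. From path counts to the algorithm

The algorithm changes the digraph as it moves. We show that it rarely meets its own changes.

A *run* starts from a configuration, an active position and a hidden set $Z$. It follows the algorithm until a copy is stored without an eviction, or a hidden position becomes active. Let $R$ be its number of evictions.

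Fix a basic constant $\xi\in(0,1/400]$ with $D^{1-k}\le n^{-\xi}$. In the variable regime $\Lambda\le D^3$, so we may take $\xi=1/400$.

**Lemma 9.** Let $n^{-\xi/4}\le\gamma\le1/2$. Condition on information $\mathcal F$ that determines the starting configuration, the active position, the set $Z$, and the hash values of all positions of present keys other than the active and hidden ones. Assume that:

* the hash value of the active position is uniform given $\mathcal F$;
* the run's random choices are independent of $\mathcal F$ and the hash values;
* $\mathcal G$ is an event determined by the hash values, on which (G1) holds and every configuration reachable in the run has a digraph decaying at rate $\gamma$.

Then, for all integers $t\ge0$,
$$\Pr(R>t,\ \mathcal G\mid\mathcal F)\le4e^{-\xi\gamma t/24}.$$

*Proof.* Let $v_j$ be the bucket probed after $j$ evictions, and let $x_j$ be the key that probes it. Then $x_0v_0x_1v_1\dots$ is a non-backtracking walk in $G$. Say that step $j$ *repeats* if it takes place and $x_j$ or $v_j$ has appeared earlier. Put $L=k+\lceil3\gamma^{-1}\ln n\rceil$, so that $L+1\le4\gamma^{-1}\ln n$.

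*Repeats after the first $k$ steps.* Fix hash values in $\mathcal G$, and start from any reachable state. Let $j\ge k$, and condition on the walk up to $v_{j-k}$. The next $2k$ edges lie in a ball with at most one cycle.

In a graph with at most one cycle, at most two non-backtracking walks of a given length join two given vertices. So any given vertex equals $x_j$ or $v_j$ with probability at most $2D^{1-k}$.

Once a non-backtracking walk moves away from the cycle, it keeps moving away. A vertex visited twice within these $2k$ edges therefore lies on the cycle or on the path from $v_{j-k}$ to the cycle. There are at most $6k$ such vertices. Adding the vertices visited up to $v_{j-k}$ leaves at most $8j$ candidates for a repeat. Hence
$$\Pr(\text{some step }j\in[k,L]\text{ repeats})\le16L^2n^{-\xi}=o(n^{-\xi/3}). \tag{8}$$

*Large $t$.* Suppose that $R>L$ and no step in $[k,L]$ repeats. Then $v_k,\dots,v_L$ follows a path counted by $P_{L-k}$ in the digraph as it stood at step $k$. Each such path is followed with probability at most $D^{-(L-k)}$. So this event has probability at most $3ne^{-\gamma(L-k)}\le3n^{-2}$.

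Together with (8), this shows that $\Pr(R>L)\le n^{-\xi/3}$ from every reachable state. Iterating, for $t\ge L$,
$$\Pr(R>t)\le n^{-(\xi/3)\lfloor(t+1)/(L+1)\rfloor}\le e^{-\xi\gamma t/24}.$$

*Small $t$.* Let $t<L$. Consider the subgraph of $G$ formed by the positions of present keys that are neither hidden nor initially active. Call a bucket *bad* if its ball of radius $2k$ in this subgraph contains a cycle or contains $x_0$.

The bad buckets and the initial digraph are determined by $\mathcal F$. We may assume that there are at most $2n^{0.6}$ bad buckets and that the initial digraph decays at rate $\gamma$, since otherwise $\mathcal G$ fails.

The bucket $v_0$ is uniform. If it is not bad, no step $j\le k$ repeats. The probability that $R>t$ with no repeat up to step $t$ is at most $P_t/(nD^t)$. Using (8) for the other repeats,
$$\Pr(R>t,\ \mathcal G\mid\mathcal F)\le3e^{-\gamma t}+2n^{-0.4}+o(n^{-\xi/3})\le4e^{-\xi\gamma t/24},$$
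because $\gamma t\le4\ln n$. ∎

## 6. Proofs of the theorems

**Proof of Theorem 1.** Let $\mathcal G$ be the event that (G1) and the conclusion of Proposition 7 hold. Each walk is a run with $Z=\emptyset$. Its initial position has never been probed. Its hash value is therefore uniform given the past and all other hash values.

By Lemma 9, there is a constant $\gamma'>0$ such that the number $R_j$ of evictions in the $j$th walk satisfies
$$\Pr(R_j>t,\ \mathcal G\mid\mathcal H_{j-1})\le4e^{-\gamma't}.$$
Here $\mathcal H_j$ is the history of the first $j$ walks, and $R_j=0$ if an earlier walk never ends. An insertion consists of $r$ walks, so the tail bound follows. A union bound gives the $C\ln n$ maximum.

For the total, put $R_j'=R_j$ if $\Pr(\mathcal G\mid\mathcal H_j)\ge1/2$, and $R'_j=0$ otherwise. By Doob's maximal inequality, $R_j'=R_j$ for all $j$ except with probability at most $2\Pr(\mathcal G^c)=o(1)$. Also,
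$$\Pr(R_j'>t\mid\mathcal H_{j-1})\le2\Pr(R_j>t,\ \mathcal G\mid\mathcal H_{j-1})\le8e^{-\gamma't}.$$
There are $O(n)$ walks, so $\mathbb E\exp\big(\frac{\gamma'}2\sum_jR_j'\big)\le e^{O(n)}$. Markov's inequality gives $\sum_jR_j'\le Cn$ whp. ∎

**Proof of Theorem 3.** At most $(1-\varepsilon)n$ buckets are full, so every eviction digraph has at most $(1-\varepsilon)Dn$ arcs. Moreover $D\ge I\ge\ln C$. For large $C$, Proposition 8 applies with $\delta=\varepsilon$. It gives decay at rate $\gamma=c_1\varepsilon^{1+\theta}\ge n^{-1/1600}$. Apply Lemma 9 as in the preceding proof. ∎

**Proof of Theorem 2.** Call a probe *fresh* if its position has never been probed before. The fresh probes form an initial segment of a sequence of independent uniform buckets.

Any other probe returns a key to a bucket from which it was evicted. That bucket is still full, since there are no deletions. So each bucket holds as many keys as it has received fresh probes, up to a maximum of $b$.

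Put $\delta=\ell/(2db)$ and $f=\lfloor(1-\delta)dbn\rfloor$. By (1) and the assumptions,
$$\frac1{4D^2}\le\delta\le\frac12,\qquad 2D\ge db\ge\ln(1/\varepsilon)\ge\ln C .$$

*Fewer than $f$ fresh probes occur.* By Poisson approximation, the expected fraction of free slots after $f$ independent uniform probes is at most
$$\tfrac1b\,\mathbb E\big(b-\mathrm{Poisson}((1-\delta)db)\big)^++\frac{2db}n
\le e^{\delta db}\varepsilon_0+\frac{2db}n
=\varepsilon e^{-\ell/2}+\frac{2db}n .$$
The inequality compares the two Poisson distributions term by term. By McDiarmid's inequality, the fraction is whp at most $\varepsilon e^{-\ell/2}+2n^{-1/3}$. This is less than $\varepsilon$, because
$$\varepsilon(1-e^{-\ell/2})\ge\frac{\varepsilon}{4D}\ge\frac{n^{-1/4}}{4(\ln n)^2}.$$
The table always has a free fraction of at least $\varepsilon$. So whp fewer than $f$ fresh probes are ever made. Call this event $\mathcal G_1$.

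*Fresh probes occur frequently.* Divide each insertion into runs, each starting with a fresh probe. In a run, hide all other positions of present keys that have never been probed. The run then ends just before the next fresh probe, or when the insertion ends.

Consider one of the first $f$ runs, and let $m$ keys be stored. Each arc corresponds to a distinct unused position that has been probed. So every configuration reachable in the run has at most
$$\min\{(d-1)m,\ f-m\}\le(1-\delta)Dn$$
arcs. To see the inequality, use the first term if $m\le(1-\delta)bn$, and the second otherwise.

For large $C$ we have $D\ge D_0$ and $I\ge0.3D\ge2\ln(1/\delta)$. Let $\mathcal G_0$ be the event that (G1) and the conclusion of Proposition 8, with $\alpha=1$, hold. The rate $c_1\delta^{1+\theta}$ is at least $1/\mathrm{polylog}\,n$. Lemma 9, with $\mathcal F$ the history before the run, gives
$$\mathbb E(R\,\mathbf 1_{\mathcal G_0}\mid\mathcal F)=O_\theta(\delta^{-1-\theta})$$
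for each of the first $f$ runs.

At load $1-\varepsilon'$, at least $\varepsilon'n$ buckets have room. Each fresh probe therefore ends the insertion with conditional probability at least $\varepsilon'$. So the expected number of runs in the insertion is at most $1/\varepsilon'$.

Whether a run starts is determined by the history before it. Summing over runs, with $\mathcal G=\mathcal G_0\cap\mathcal G_1$, gives
$$\mathbb E(T\,\mathbf 1_{\mathcal G})=O_\theta\big(\delta^{-1-\theta}/\varepsilon'\big).$$
Since $\Pr(\mathcal G)=1-o(1)$ and $\delta=\ell/(2db)$, the theorem follows. ∎
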